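\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fA}{\mathfrak A}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}

\title{Tracy--Widom universality at the edge of interacting\\ one-dimensional quantum gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

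\begin{document}
\maketitle

\begin{abstract}
We study the ground state of a one-dimensional quantum gas in a general trap, with a short-range repulsion of arbitrary fixed strength. The main example is the trapped Lieb--Liniger gas. In the semiclassical limit, we prove that the particles near the edge converge to the Airy point process, in total variation and at a polynomial rate. In particular, the rightmost particle has Tracy--Widom fluctuations, as predicted by St\'ephan, and mesoscopic statistics near the edge obey a Szeg\H{o}-type central limit theorem. We also show that the imaginary-time world lines converge to the Airy line ensemble.

No integrability is used. The proof analyses the interacting dynamics near a turning point, in a way that resembles the quantum action-angle conjugation which Deleporte and Lambert applied to free fermions.
\end{abstract}

\section{Introduction}

\paragraph{Trapped gases.}
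Consider bosons or spinless fermions on the line, with $n$-particle Hamiltonian
\begin{equation}\label{H}
H_n=\sum_{j=1}^n\big(-\hbar^2\partial_{x_j}^2+V(x_j)-\mu\big)+\sum_{i<j}w\Big(\frac{x_i-x_j}{\hbar}\Big),
\end{equation}
defined through its quadratic form. The trap $V$, the chemical potential $\mu$ and the interaction $w$ are fixed, and $\hbar\to0$. We make two assumptions.
\begin{itemize}
\item[(V)] $V$ is continuous, grows at most polynomially and tends to $+\infty$ at $\pm\infty$, and $\mu>\min V$. Near the point $x_+=\max\{V\le\mu\}$, the function $V$ is $C^2$, and $V'(x_+)>0$.
\item[(W)] $w$ is an even, finite, non-negative measure, and $w(\{|x|>R\})\le CR^{-1-\alpha}$ for some $\alpha\in(0,1)$ and all $R>0$. For bosons, we also require $w(\{0\})>0$.
\end{itemize}
Thus bosons have a contact repulsion, to which one may add, for instance, a dipolar tail. The choice $w=g\delta_0$ is the Lieb--Liniger gas \cite{LL} in a trap.

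The minimum $E=\min_{n\ge0}\inf\operatorname{spec}H_n$ is attained (see Section~\ref{sec:tools}). We fix a minimiser $N$ and a ground state $\Psi$ of $H_N$. It is determined by its restriction to the chamber $\Lambda_N=\{x_1>\dots>x_N\}$, where we take it non-negative and normalised. The positions of the particles have law $\Psi^2$.

For fermions with $w=0$, these positions form the determinantal process of a spectral projector of $-\hbar^2\Delta+V$. Near $x_+$, this process converges to the Airy point process \cite{Ei,DLMS,Bo,DL1}. When the trap has a single well, Deleporte and Lambert \cite{DL2} proved a Szeg\H{o}-type central limit theorem for its smooth linear statistics. An interaction destroys the determinantal structure. In the scaling \eqref{H}, its range is comparable to the distance between particles, so it is not a perturbation. The bulk is then expected to be a Luttinger liquid, with exponents that depend on the position and differ from those of free fermions \cite{BD}.

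The edge should be simpler, because the gas is dilute there. On this basis, St\'ephan \cite{St} predicted that the rightmost particle of the trapped Lieb--Liniger gas follows the Tracy--Widom law, with the centring and the scale of free fermions. He checked the analogous prediction numerically on a spin chain, and noted that the argument is difficult to prove. Indeed, the edge consists of a few particles with energies of order $\hbar^{2/3}$. They are coupled to a strongly correlated bulk, whose energy is of order $\hbar^{-1}$ and whose state is unknown.

To our knowledge, edge limit theorems for such gases have only been available when $\Psi^2$ is explicit. This is the case for impenetrable bosons \cite{Gi} and for inverse-square interactions in special traps \cite{SLMS}. The rigorous results on the trapped Lieb--Liniger gas of which we are aware concern its energy and its macroscopic density \cite{LSY}.

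\paragraph{Main results.}
We prove the prediction of \cite{St} for the whole class (V)--(W). Set
\[
\ell=\Big(\frac{\hbar^2}{V'(x_+)}\Big)^{1/3},\qquad \lambda=\frac\ell\hbar,\qquad y_j=\frac{x_j-x_+}{\ell}.
\]
The Airy point process is the determinantal process with kernel $\int_0^\infty\Ai(x+s)\Ai(y+s)\dd s$. Its largest point has the GUE Tracy--Widom distribution function $F_2$ \cite{TW94}.

\begin{theorem}[Ground state]\label{thm:1}
Assume {\rm(V)} and {\rm(W)}. There are $\kappa,C>0$ such that the following holds for all small $\hbar$. The restrictions to $[-\hbar^{-\kappa},\infty)$ of the point process $\sum_j\delta_{y_j}$ and of the Airy point process are at total variation distance at most $C\hbar^\kappa$. In particular,
\[
\sup_{s\in\R}\big|\mathbb P(x_1\le x_++\ell s)-F_2(s)\big|\le C\hbar^\kappa .
\]
\end{theorem}

The window contains a growing number of particles. We thus obtain, for an interacting gas, an edge counterpart of the central limit theorem of \cite{DL2}.

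\begin{cor}[Szeg\H{o}-type CLT]\label{cor:clt}
Let $f\in C_c^\infty(\R,\R)$ and let $L=L(\hbar)\to\infty$ with $L\le\hbar^{-\kappa/2}$. Then $\sum_jf(y_j/L)-L^{3/2}\mathrm m(f)$ converges in distribution to a centred Gaussian variable of variance $\Sigma^2(f)$, where
\[
\mathrm m(f)=\frac1\pi\int_0^\infty\!\sqrt x\,f(-x)\dd x,\qquad
\Sigma^2(f)=\int_0^\infty k\,\Big|\int_\R e^{ik\theta}f(-\theta^2)\frac{\mathrm d\theta}{2\pi}\Big|^2\dd k .
\]
\end{cor}

\begin{example}
Take the Lieb--Liniger gas with one-body operator $-\partial_x^2+x^2-\nu$ and interaction $g\sqrt\nu\,\delta_0$, where $g>0$ is fixed and $\nu\to\infty$. After a dilation by $\sqrt\nu$, this is \eqref{H} with $\hbar=1/\nu$, $V=x^2$, $\mu=1$ and $w=g\delta_0$. Theorem~\ref{thm:1} states that the law of $(4\nu)^{1/6}(x_1-\sqrt\nu)$ converges to $F_2$ for every $g>0$. This is the prediction of \cite[Section~2.1]{St}.
\end{example}

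\begin{example}
The tail of the interaction $w(x)=\beta(\beta-2)/(2x^2)$ corresponds to the excluded value $\alpha=0$. In a harmonic trap, $\Psi^2$ is then the Gaussian $\beta$-ensemble \cite{SLMS}. Its largest point follows the Tracy--Widom law of index $\beta$ \cite{RRV}, which is not $F_2$ when $\beta\neq2$.
\end{example}

Our second result concerns imaginary time. On $L^2(\Lambda_N)$, the semigroup generated by $\cH=\lambda^2(H_N-E)$ preserves positivity and fixes $\Psi$. It therefore defines a stationary Markov process $y(t)=(y_1(t),\dots,y_N(t))$, the \emph{world lines} of the gas. For $t_1<\dots<t_m$ and bounded functions $B_i$ of the rescaled configuration,
\begin{equation}\label{fdd}
\mathbb E\prod_{i=1}^mB_i(y(t_i))=\big\langle\Psi,B_1e^{-(t_2-t_1)\cH}B_2\cdots e^{-(t_m-t_{m-1})\cH}B_m\Psi\big\rangle .
\end{equation}
We denote by $(\mathcal A_j)_{j\ge1}$ the stationary Airy line ensemble \cite{PS,CH}. Its top curve is the Airy$_2$ process.

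\begin{theorem}[World lines]\label{thm:2}
Assume {\rm(V)} and {\rm(W)}. The world lines have a continuous version. For every $k\ge1$, the process $(y_1,\dots,y_k)$ converges in distribution to $(\mathcal A_1,\dots,\mathcal A_k)$ as $\hbar\to0$, for the topology of locally uniform convergence.
\end{theorem}

\paragraph{Proof strategy and additional comments.}
Part of our argument resembles the method of \cite{DL2}. There, instead of computing with eigenfunctions, one conjugates by a quantum action-angle map. The time along the Fermi curve becomes the coordinate, the Fermi projector becomes a Hardy projection, and the relevant operators become approximately Toeplitz.

In \cite{DL2}, this is a one-body statement which holds along the whole Fermi curve. We show that, on the arc close to the turning point, it remains true for the interacting dynamics. Namely, the Jordan--Wigner fermion field, written in the angle variable, is translated at unit speed by $e^{-it\cH}$, up to a small error (Proposition~\ref{prop:conj}). The one-body density matrix is then approximately Toeplitz in the angle, and the inequality $\cH\ge0$ forces its symbol to be a step function. Finally, a state whose density matrix is close to a projection is close to a determinantal state. We never need to describe the bulk.

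Several other ingredients are classical. The use of fermionic variables for bosons goes back to \cite{Gi}, and to \cite{CS} at finite coupling. Our a priori bounds combine localisation in Fock space \cite{Le} with a local exclusion estimate in the spirit of \cite{LS}. The characterisation of a Fermi sea by positivity of the energy is standard for free dynamics \cite[Section~5.3]{BR}.

As in \cite{St} and \cite{DL2}, we prescribe $\mu$ rather than $N$. We do not treat lattice models or positive temperatures, and we have not tried to optimise $\kappa$.

\paragraph{Organisation of the paper.}
Theorem~\ref{thm:1} is proved in Section~\ref{sec:2}. Section~\ref{sec:aa} introduces the action-angle variables and Section~\ref{sec:tools} gives the a priori bounds. The many-body conjugation is established in Section~\ref{sec:conj}, and the Toeplitz structure in Section~\ref{sec:toep}. Section~\ref{sec:end} concludes the proofs of Theorem~\ref{thm:1} and Corollary~\ref{cor:clt}. Theorem~\ref{thm:2} is proved in Section~\ref{sec:3}. The appendix contains the proof of a commutator identity.

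\section{Ground state -- Proof of Theorem~\ref{thm:1}}\label{sec:2}

Throughout, $\lambda=(\hbar V'(x_+))^{-1/3}\ge1$ is the large parameter. The constant $C$ and the integer $K$ depend only on $(V,\mu,w)$ and may increase from line to line. We write $\langle x\rangle=1+|x|$ and, for $\psi$ in the Schwartz space $\cS$,
\[
|\psi|_k=\max_{i,j\le k}\ \sup_x\,\langle x\rangle^i|\psi^{(j)}(x)|.
\]
Inner products are antilinear in the first argument.

\subsection{Action-angle variables at the edge}\label{sec:aa}

From now on, positions are measured in edge units: we write $x$ for $(x-x_+)/\ell$. Then
\[
\lambda^2H_n=\sum_j\big(-\partial_{x_j}^2+U(x_j)\big)+\sum_{i<j}w_\lambda(x_i-x_j),
\]
where $U(x)=\lambda^2(V(x_++\ell x)-\mu)$ and $\int F\dd w_\lambda=\lambda\int F(r/\lambda)\dd w(r)$. Since $\ell V'(x_+)=\lambda^{-2}$, assumption (V) gives
\begin{equation}\label{U}
\begin{gathered}
U(x)\ge-C\min(\langle x\rangle,\lambda^2),\qquad |U(x)-x|\le C\lambda^{-2}\langle x\rangle^K,\\
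U(x)\ge C^{-1}\min(x,\lambda^2)\quad\text{for }x\ge0 .
\end{gathered}
\end{equation}
By (W), we have $w_\lambda(\{|r|>R\})\le C\lambda^{-\alpha}R^{-1-\alpha}$ and $\int|r|\dd w<\infty$. Hence
\begin{equation}\label{w}
\int_{|r|\le1}\Big(r^2+\frac{|r|}\lambda\Big)\dd w_\lambda+\int_{|r|>1}|r|^{1/2}\dd w_\lambda\le C\lambda^{-\alpha}.
\end{equation}

The model operator is $h=-\partial_x^2+x$. Its Hamilton flow is $\dot x=2\xi$, $\dot\xi=-1$. The energy $\xi^2+x$ and the time $\theta=-\xi$ are conjugate variables, which play the role of the action and the angle. The Fermi curve is parametrised by $x=-\theta^2$, and $\Sigma^2(f)$ is an $H^{1/2}$ seminorm in this parameter. Here the quantum action-angle map is explicit. We write $\psi_t=e^{-ith}\psi$ and $\Pi=\1_{(-\infty,0]}(h)$. The kernel of $\Pi$ is the Airy kernel.

\begin{prop}\label{prop:aa}
The formula $\cU\psi(\theta)=(2\pi)^{-1/2}\int e^{i\theta^3/3+i\theta x}\psi(x)\dd x$ defines a unitary operator on $L^2(\R)$ and an automorphism of $\cS$, with $\cU h\,\cU^*=-i\partial_\theta$. Thus $\cU\Pi\,\cU^*$ is a Hardy projection and $\cU\psi_t=(\cU\psi)(\cdot-t)$. Moreover, for each $k$ there are $C,K$ such that, for $t\in\R$ and $0<\delta<1$,
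\begin{equation}\label{aa}
|\psi_t|_k\le C\langle t\rangle^K|\psi|_K,\qquad
\big\|\1\{|h|\notin[\delta,\delta^{-1}]\}\psi\big\|_{2}\le C\delta^{1/2}|\psi|_K .
\end{equation}
\end{prop}

\begin{proof}
The Fourier transform turns $h$ into $\theta^2-i\partial_\theta$, and the factor $e^{i\theta^3/3}$ removes $\theta^2$. Both operations are unitary and are automorphisms of $\cS$. The first bound holds because translations act on $\cS$ with polynomial growth. For the second, the spectral measure of $\psi$ has density $|\widehat{\cU\psi}|^2$. This density is bounded by $C|\psi|_K^2$, and so is its second moment.
\end{proof}

\subsection{Many-body tools}\label{sec:tools}

For both statistics we work in $\cF=\bigoplus_{n\ge0}L^2(\Lambda_n)$, and we view $\Phi\in\cF$ as a function of finite subsets $X\subset\R$. Let
\[
(b(x)\Phi)(X)=\Phi(X\cup\{x\}),\qquad S(x)=(-1)^{\#\{x_j\in X\,:\,x_j>x\}},\qquad a(x)=S(x)b(x).
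\]
Identifying $\Phi$ with its antisymmetric extension makes $\cF$ the fermionic Fock space, and $a(\psi)=\int\overline{\psi(x)}a(x)\dd x$ is its annihilation operator. Hence $a(\psi)$ and its adjoint $a^*(\psi)$ satisfy the canonical anticommutation relations and have norm $\|\psi\|_2$. We write $a^\#$ for either of them.

Let $\cQ$ be the space of vectors with finitely many non-zero components, each in the form domain of $H_n$. These components lie in $H^1(\Lambda_n)$, and for fermions they vanish on the boundary. For $\Phi\in\cQ$, put
\[
a'(x)\Phi=S(x)\,\partial_x\big(b(x)\Phi\big),\qquad P(x)\Phi=b(x)b(x)\Phi ,
\]
the latter being a boundary trace. The densities of particles, of kinetic energy and of interaction energy are
\[
\rho_\Phi(x)=\|a(x)\Phi\|^2,\qquad \tau_\Phi(x)=\|a'(x)\Phi\|^2,\qquad v_\Phi(x)=\int\|b(x+r)b(x)\Phi\|^2\dd w_\lambda(r).
\]
We set $e_\Phi=\tau_\Phi+v_\Phi$ and drop the index when there is no ambiguity. The quadratic form of $\lambda^2\bigoplus_nH_n$ is $\fq(\Phi)=\int(\tau+U\rho+\frac12v)$. For fermions $P(x)\Phi=0$, while for bosons $w_\lambda(\{0\})=\lambda w(\{0\})$. In both cases,
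\begin{equation}\label{contact}
\|P(x)\Phi\|^2\le C\lambda^{-1}e_\Phi(x).
\end{equation}

\begin{lem}[Exclusion and regularity]\label{lem:excl}
For $\Phi\in\cQ$, a bounded interval $J$ and $|r|\le1$,
\begin{align}
\int_J\rho&\le\|\Phi\|^2+C\Big(|J|^2+\frac{|J|}\lambda\Big)\int_Je,\label{excl}\\
\int_J\big\|(a(x+r)-a(x))\Phi\big\|^2\dd x&\le C\Big(r^2+\frac{|r|}\lambda\Big)\int_{J+[-1,1]}e.\label{reg}
\end{align}
\end{lem}

\begin{proof}
For $r>0$, let $Z(J,r)$ be the number of indices $i$ such that $x_i,x_{i+1}\in J$ and $x_i-x_{i+1}\le r$. Fix $i$ and all the variables but $x_i$. The values of $x_i$ for which $i$ is counted form an interval $J'\subset J$, of length at most $r$, with left endpoint $x_{i+1}$. If it is not empty, then
\[
\int_{J'}|\Phi|^2\dd x_i\le2r\,|\Phi|^2\big|_{x_i=x_{i+1}}+r^2\int_{J'}|\partial_{x_i}\Phi|^2\dd x_i .
\]
Integrating over the other variables, summing over $i$ and using \eqref{contact}, we get
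\begin{equation}\label{Z}
\langle\Phi,Z(J,r)\Phi\rangle\le2r\int_J\|P(x)\Phi\|^2\dd x+r^2\int_J\tau\le C\Big(r^2+\frac r\lambda\Big)\int_Je .
\end{equation}
The number of particles in $J$ is at most $1+Z(J,|J|)$, which gives \eqref{excl}.

For \eqref{reg}, a change of variable reduces us to $r>0$, provided that we only use $e$ on $J+[0,r]$. We write
\[
a(x+r)-a(x)=S(x)\big(b(x+r)-b(x)\big)+\big(S(x+r)-S(x)\big)b(x+r).
\]
Applied to $\Phi$, the first term has squared norm at most $r\int_x^{x+r}\tau$. The second vanishes unless the particle at $x+r$ has a neighbour in $(x,x+r)$. Its squared norm, integrated over $x\in J$, is thus at most $4\langle\Phi,Z(J+[0,r],r)\Phi\rangle$, and \eqref{Z} applies.
\end{proof}

Covering the compact set $\{U\le1\}$ by short intervals, we deduce from \eqref{excl} that $\lambda^2H_n\ge n-C_\hbar$. Each $H_n$ has compact resolvent, so the minimum $E$ is attained. We extend $\cH$ to $\cF$ as $\lambda^2\bigoplus_n(H_n-E)$ and denote its form by $\fh=\fq-\lambda^2E\|\cdot\|^2$. Then
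\[
\cH\ge0,\qquad\cH\Psi=0 .
\]
The norm $\|\Phi\|_\cQ^2=\fh(\Phi)+\|\Phi\|^2$ is invariant under $e^{-it\cH}$, and $\|\Psi\|_\cQ=1$. The next result shows that this norm controls the energy near the edge, although the total energy diverges.

\begin{prop}[Local energy bounds]\label{prop:loc}
For $\Phi\in\cQ$, $k\in\mathbb Z$ and $1\le R\le\lambda^2$,
\[
\int_k^{k+1}e\le C\langle k\rangle^{3/2}\|\Phi\|_\cQ^2,\qquad
\int_k^{k+1}\rho\le C\langle k\rangle^{1/2}\|\Phi\|_\cQ^2,\qquad
\int_R^\infty\rho\le\frac CR\|\Phi\|_\cQ^2 .
\]
\end{prop}

\begin{proof}
We may assume that $\Phi$ has $n$ particles, and we extend it to a symmetric function on $\R^n$ of the same norm. Let $\chi,\zeta$ be real Lipschitz functions with $\chi^2+\zeta^2=1$. For $T\subset\{1,\dots,n\}$, put
\[
\Phi_T=\Phi\prod_{j\in T}\chi(x_j)\prod_{j\notin T}\zeta(x_j).
\]
By the IMS formula, the energies of the functions $\Phi_T$ add up to $\fq(\Phi)+\int(\chi'^2+\zeta'^2)\rho$.

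The function $\Phi_T$ is symmetric in the variables outside $T$, and for fermions it vanishes when two of them coincide. So the terms of its energy which involve only these variables are at least $\lambda^2E\|\Phi_T\|^2$. The remaining terms, summed over $T$, equal
\[
\int\big\|\partial_x\big(\chi(x)b(x)\Phi\big)\big\|^2\dd x+\int\chi^2U\rho
+\frac12\iint\big(1-\zeta(x)^2\zeta(x+r)^2\big)\|b(x+r)b(x)\Phi\|^2\dd x\dd w_\lambda(r).
\]
We use $\|(\chi u)'\|^2\ge\frac12\chi^2\|u'\|^2-\chi'^2\|u\|^2$ and $1-\zeta(x)^2\zeta(x+r)^2\ge\chi(x)^2$. This gives
\begin{equation}\label{IMS}
\int\chi^2\big(\tfrac12e+U\rho\big)\le\fh(\Phi)+\int(2\chi'^2+\zeta'^2)\rho .
\end{equation}

Let $M_j=\min(\langle j\rangle,\lambda^2)$ and $\delta\in(0,1)$. Split $[j,j+1]$ into $\lceil\delta^{-1}M_j^{1/2}\rceil$ equal intervals and apply \eqref{excl} to each of them. Since $\lambda\ge M_j^{1/2}$, we obtain
\begin{equation}\label{cell}
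M_j\int_j^{j+1}\rho\le2\delta^{-1}M_j^{3/2}\|\Phi\|^2+C\delta\int_j^{j+1}e .
\end{equation}
Now take $\chi=\frac12\exp(-|x-k|)$ in \eqref{IMS}, so that $2\chi'^2+\zeta'^2\le3\chi^2$. On $[j,j+1]$, we have $3-U\le CM_j$ by \eqref{U}, and $\chi$ varies by a bounded factor. Hence
\[
\frac12\int\chi^2e\le\fh(\Phi)+C\delta^{-1}\|\Phi\|^2\sum_j\exp(-2|j-k|)M_j^{3/2}+C\delta\int\chi^2e .
\]
We fix $\delta$ small enough to absorb the last term. As $M_j\le M_k\langle j-k\rangle$, it follows that $\int_k^{k+1}e\le CM_k^{3/2}\|\Phi\|_\cQ^2$. This proves the first bound, and \eqref{cell} then gives the second.

For the third, choose $\chi=0$ on $(-\infty,R/2]$ and $\chi=1$ on $[R,\infty)$, with $|\chi'|+|\zeta'|\le C/R$. By \eqref{U}, the left side of \eqref{IMS} is at least $C^{-1}R\int_R^\infty\rho$. By the second bound, the right side is at most $(1+CR^{-1/2})\|\Phi\|_\cQ^2$.
\end{proof}

\subsection{Many-body action-angle theorem}\label{sec:conj}

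We first compute the commutator of $\cH$ with a fermionic creation operator. The proof is in Appendix~\ref{app}.

\begin{lem}\label{lem:id}
For $\psi\in\cS$, the operators $a^\#(\psi)$ preserve $\cQ$. For $\Phi,\Theta\in\cQ$, define
\[
\mathcal C_\psi(\Phi,\Theta)=\fh(\Phi,a^*(\psi)\Theta)-\fh(a(\psi)\Phi,\Theta).
\]
Then $\mathcal C_\psi(\Phi,\Theta)=\langle\Phi,a^*(-\psi''+U\psi)\Theta\rangle+\mathcal R_1+\mathcal R_2$, where
\begin{align*}
\mathcal R_1&=2\int\big\langle P(x)\Phi,\big(\psi(x)a'(x)-\psi'(x)a(x)\big)\Theta\big\rangle\dd x,\\
\mathcal R_2&=\frac12\iint_{r\ne0}\big\langle a(x+r)a(x)\Phi,\big(\psi(x)a(x+r)-\psi(x+r)a(x)\big)\Theta\big\rangle\dd x\dd w_\lambda(r).
\end{align*}
\end{lem}

The measure $w_\lambda$ has mass of order $\lambda$, but both remainders are small. The first contains the contact amplitude, which a strong repulsion suppresses. The second contains a difference which vanishes at $r=0$.

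\begin{prop}\label{prop:comm}
For $\psi\in\cS$ and $\Phi,\Theta\in\cQ$,
\begin{align}
\big|\mathcal C_\psi(\Phi,\Theta)-\langle\Phi,a^*(h\psi)\Theta\rangle\big|&\le C\lambda^{-\alpha/2}|\psi|_K\|\Phi\|_\cQ\|\Theta\|_\cQ,\label{comm}\\
\|a^\#(\psi)\Phi\|_\cQ&\le C|\psi|_K\|\Phi\|_\cQ .\label{bdd}
\end{align}
\end{prop}

\begin{proof}
For \eqref{comm}, we may assume $|\psi|_K=\|\Phi\|_\cQ=\|\Theta\|_\cQ=1$. By \eqref{U}, replacing $U\psi$ by $x\psi$ costs at most $C\lambda^{-2}$. Let $p(x)=\langle x\rangle^{-3}$. By Proposition~\ref{prop:loc}, $\int p\,(e+\rho)\le C$ for both $\Phi$ and $\Theta$. The Cauchy--Schwarz inequality and \eqref{contact} then give $|\mathcal R_1|\le C\lambda^{-1/2}$.

We split $\mathcal R_2$ in two parts. For $0<|r|\le1$,
\[
\big\|\big(\psi(x)a(x+r)-\psi(x+r)a(x)\big)\Theta\big\|\le Cp(x)\Big(\big\|(a(x+r)-a(x))\Theta\big\|+|r|\rho_\Theta(x)^{1/2}\Big).
\]
By Cauchy--Schwarz for the measure $p(x)\dd x\dd w_\lambda(r)$, together with \eqref{reg} and Proposition~\ref{prop:loc}, this range contributes at most
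\[
C\Big(\int p\,v_\Phi\Big)^{1/2}\Big(\int_{|r|\le1}\big(r^2+|r|/\lambda\big)\dd w_\lambda\Big)^{1/2}.
\]
For $|r|>1$, the two terms in $\mathcal R_2$ are exchanged by $(x,r)\mapsto(x+r,-r)$. Their contribution is at most
\[
C\Big(\int p\,v_\Phi\Big)^{1/2}\Big(\iint_{|r|>1}p(x)\rho_\Theta(x+r)\dd x\dd w_\lambda(r)\Big)^{1/2}.
\]
Here $\int p(x)\rho_\Theta(x+r)\dd x\le C|r|^{1/2}$, by the second bound of Proposition~\ref{prop:loc}. In view of \eqref{w}, we get $|\mathcal R_2|\le C\lambda^{-\alpha/2}$, which proves \eqref{comm}.

For \eqref{bdd}, write $a=a(\psi)$. The relation $aa^*+a^*a=\|\psi\|_2^2$ gives
\[
\fh(a^*\Phi)+\fh(a\Phi)=\|\psi\|_2^2\,\fh(\Phi)+\operatorname{Re}\big(\mathcal C_\psi(a^*\Phi,\Phi)-\mathcal C_\psi(\Phi,a\Phi)\big).
\]
The quantity $Y^2=\|a^*\Phi\|_\cQ^2+\|a\Phi\|_\cQ^2$ is finite by Lemma~\ref{lem:id}. By \eqref{comm}, it satisfies $Y^2\le C|\psi|_K^2\|\Phi\|_\cQ^2+C|\psi|_K\|\Phi\|_\cQ\,Y$, and the claim follows.
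\end{proof}

Recall that $\psi_t$ is the translate of $\psi$ by $t$ in the angle variable. We can now show that the interacting dynamics acts on the fermion field by this translation.

\begin{prop}[Many-body action-angle theorem]\label{prop:conj}
For $\psi\in\cS$, $\Theta\in\cQ$ and $t\in\R$,
\[
\big\|\big(e^{-it\cH}a^\#(\psi)-a^\#(\psi_t)e^{-it\cH}\big)\Theta\big\|\le C\lambda^{-\alpha/4}\langle t\rangle^K|\psi|_K\|\Theta\|_\cQ .
\]
\end{prop}

\begin{proof}
Let $D^\#$ be the operator on the left side. For $\Phi,\Theta\in\cQ$ in the domain of $\cH$, put $\Phi_s=e^{i(t-s)\cH}\Phi$ and $\Theta_s=e^{-is\cH}\Theta$. Then
\[
\frac{\mathrm d}{\mathrm ds}\langle\Phi_s,a^*(\psi_s)\Theta_s\rangle=i\,\mathcal C_{\psi_s}(\Phi_s,\Theta_s)-i\langle\Phi_s,a^*(h\psi_s)\Theta_s\rangle .
\]
We integrate from $0$ to $t$, and use \eqref{comm}, \eqref{aa} and the invariance of $\|\cdot\|_\cQ$. For $a^\#=a^*$, this yields
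\begin{equation}\label{weak}
|\langle\Phi,D^\#\Theta\rangle|\le C\lambda^{-\alpha/2}\langle t\rangle^K|\psi|_K\|\Phi\|_\cQ\|\Theta\|_\cQ .
\end{equation}
By density, \eqref{weak} holds for all $\Phi,\Theta\in\cQ$. Taking the adjoint and multiplying on both sides by $e^{-it\cH}$ gives the same bound for $a^\#=a$. Finally, we choose $\Phi=D^\#\Theta$. By \eqref{bdd} and \eqref{aa}, $\|\Phi\|_\cQ\le C\langle t\rangle^K|\psi|_K\|\Theta\|_\cQ$, and the result follows.
\end{proof}

\subsection{Approximate Toeplitz structure}\label{sec:toep}

The one-body density matrix $\gamma$ of the fermion field is defined by $\langle\psi,\gamma\psi\rangle=\|a(\psi)\Psi\|^2$. Since $\cH\Psi=0$, Proposition~\ref{prop:conj} gives
\begin{equation}\label{toep}
\big\|a^\#(\psi_t)\Psi-e^{-it\cH}a^\#(\psi)\Psi\big\|\le C\lambda^{-\alpha/4}\langle t\rangle^K|\psi|_K .
\end{equation}
In particular, $\langle\psi_t,\gamma\psi_t\rangle$ is almost independent of $t$. In other words, $\cU\gamma\,\cU^*$ is approximately a Toeplitz (convolution) operator in the angle. The Fourier transform of \eqref{toep} identifies it with the Hardy projection. We write $\Pi^\perp=1-\Pi$.

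\begin{prop}\label{prop:hardy}
There is $\kappa_1>0$ such that, for all $\psi\in\cS$,
\[
\|a^*(\Pi\psi)\Psi\|+\|a(\Pi^\perp\psi)\Psi\|\le C\lambda^{-\kappa_1}|\psi|_K .
\]
\end{prop}

\begin{proof}
For $F\in C_c^\infty(\R,\R)$, write $F(u)=\int\hat F(t)e^{-itu}\dd t$, so that $F(h)\psi=\int\hat F(t)\psi_t\dd t$. The map $a^*$ is linear, $a$ is antilinear, and $\overline{\hat F(t)}=\hat F(-t)$. Hence \eqref{toep} shows that both vectors
\[
a^*(F(h)\psi)\Psi-F(\cH)a^*(\psi)\Psi,\qquad a(F(h)\psi)\Psi-F(-\cH)a(\psi)\Psi
\]
have norm at most $C\lambda^{-\alpha/4}|\psi|_K\int\langle t\rangle^K|\hat F(t)|\dd t$.

Let $0<\delta<1$. Choose $F_+$ with values in $[0,1]$, equal to $1$ on $[\delta,\delta^{-1}]$ and supported in $[\delta/2,2\delta^{-1}]$, with $j$-th derivative $O(\delta^{-j})$. Put $F_-(u)=F_+(-u)$. Then $\int\langle t\rangle^K|\hat F_\pm|\le C\delta^{-K'}$ for some $K'$. Since $\cH\ge0$, we have $F_-(\cH)=F_+(-\cH)=0$. Moreover, by \eqref{aa},
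\[
\|(\Pi-F_-(h))\psi\|_2+\|(\Pi^\perp-F_+(h))\psi\|_2\le C\delta^{1/2}|\psi|_K .
\]
The quantity to be estimated is therefore at most $C(\delta^{1/2}+\lambda^{-\alpha/4}\delta^{-K'})|\psi|_K$. We take for $\delta$ a small negative power of $\lambda$.
\end{proof}

\subsection{Determinantal structure and Szeg\H{o} asymptotics}\label{sec:end}

Let $\fA$ be the $C^*$-algebra generated by the operators $a(\psi)$, $\psi\in L^2(\R)$. We compare two states on $\fA$. The first is $\omega=\langle\Psi,\cdot\,\Psi\rangle$. The second is the gauge-invariant quasi-free state $\omega_0$ with one-body density matrix $\Pi$.

For a half-line $I=[-R,\infty)$, we have $\cF=\cF_I\otimes\cF_{\R\setminus I}$, where $\cF_I$ is built on the configurations in $I$. Because the sign $S(x)$ counts particles to the right of $x$, the operators $a(\psi)$ with $\psi\in L^2(I)$ act on the first factor only. The restrictions of $\omega$ and $\omega_0$ to these operators are given by density matrices $\varrho^I$ and $\varrho_0^I$ on $\cF_I$. For $\omega_0$, this holds because $\1_I\Pi\1_I$ is trace class. Measuring the configuration in the states $\varrho^I$ and $\varrho_0^I$ yields, respectively, the gas and the Airy point process, both restricted to $I$.

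\begin{prop}\label{prop:trace}
There is $\kappa_2\in(0,1)$ such that, with $R=\lfloor\lambda^{\kappa_2}\rfloor$ and $I=[-R,\infty)$,
\[
\|\varrho^I-\varrho_0^I\|_{1}\le CR^{-1/2},
\]
where $\|\cdot\|_1$ is the trace norm.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to finitely many modes.}
Split $[-R,R]$ into cells of length $r=R^{-4}$. Let $\cM\subset L^2(I)$ be the space of functions which are constant on each cell and vanish elsewhere. Its dimension is $2R^5$. In the state $\omega$, the mean number of particles in $L^2(I)\ominus\cM$ equals
\[
\int_R^\infty\rho_\Psi+\sum_{\text{cells }J}\frac1{2r}\iint_{J^2}\big\|(a(x)-a(y))\Psi\big\|^2\dd x\dd y .
\]
By \eqref{reg} and Proposition~\ref{prop:loc}, this is at most $C(R^{-1}+rR^{5/2})\le C/R$. The same bound holds for $\omega_0$. Indeed, the integrand is then $\int_0^\infty(\Ai(x+s)-\Ai(y+s))^2\dd s$, we have $\int_x^\infty\Ai'(s)^2\dd s\le C\langle x\rangle^{3/2}$, and the Airy density decays exponentially on the right.

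In both states, the modes of $L^2(I)\ominus\cM$ are thus empty with probability at least $1-C/R$. Each density matrix is then within $CR^{-1/2}$, in trace norm, of its restriction to the modes of $\cM$ tensored with the vacuum. It remains to compare these two restrictions.

\emph{Step 2: the modes of $\cM$.}
Let $\varphi\in\cM$ be a unit vector and let $\psi$ be its mollification at scale $s=R^{-24}$. Then $\|\varphi-\psi\|_2\le2(s/r)^{1/2}=2R^{-10}$, and $|\psi|_K$ is bounded by a constant times a fixed power of $R$. If $\kappa_2$ is small enough, Proposition~\ref{prop:hardy} gives
\begin{equation}\label{eta}
\|a^*(\Pi\varphi)\Psi\|+\|a(\Pi^\perp\varphi)\Psi\|\le\eta:=CR^{-10}.
\end{equation}
We may assume $\eta<1/2$, since the proposition is trivial for bounded $R$.

\emph{Step 3: comparison with a Slater determinant.}
Choose an orthonormal basis $(\varphi_i)$ of $\cM$ such that $\langle\varphi_i,\Pi\varphi_j\rangle=n_i\delta_{ij}$. The vectors $\Pi\varphi_i$ and $\Pi^\perp\varphi_i$ are pairwise orthogonal, with squared norms $n_i$ and $1-n_i$. We build an orthonormal family, and label each of its elements as full or empty.
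\begin{itemize}
\item If $n_i<\eta$, we take $\varphi_i$ and label it empty.
\item If $n_i>1-\eta$, we take $\varphi_i$ and label it full.
\item Otherwise, we take $n_i^{-1/2}\Pi\varphi_i$, labelled full, and $(1-n_i)^{-1/2}\Pi^\perp\varphi_i$, labelled empty.
\end{itemize}
This family has at most $4R^5$ elements, and its span $\mathcal K$ contains $\cM$.

In the state $\omega$, the occupation of a given mode disagrees with its label with probability at most $4\eta$. Indeed, by \eqref{eta}, this probability is at most $(\eta+\sqrt\eta)^2$ in the first two cases and at most $\eta^2/\eta$ in the third. In the state $\omega_0$, it is at most $\eta$. The occupation numbers commute, and the labels single out one Slater determinant in the Fock space of $\mathcal K$. Both states give it probability at least $1-16R^5\eta$. Their restrictions to $\mathcal K$, and hence to $\cM$, are therefore within $C(R^5\eta)^{1/2}\le CR^{-5/2}$ of each other.
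\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The total variation distance between the two point processes on $I$ is at most $\|\varrho^I-\varrho_0^I\|_1$. Since $R\asymp\hbar^{-\kappa_2/3}$, the first claim holds with $\kappa=\kappa_2/6$. It gives the bound on the distribution function for $s\ge-\hbar^{-\kappa}$. For smaller $s$, we use monotonicity and the exponential decay of $F_2$ at $-\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Basor and Widom \cite{BW} proved the strong Szeg\H{o} theorem for the Airy kernel: for $f\in C_c^\infty(\R,\R)$ and $z\in\R$, as $L\to\infty$,
\[
\log\det\big(1+(e^{zf(\cdot/L)}-1)\Pi\big)=zL^{3/2}\mathrm m(f)+\tfrac12z^2\Sigma^2(f)+o(1).
\]
This is the claim for the Airy point process. For small $\hbar$, the support of $f(\cdot/L)$ lies in $[-\hbar^{-\kappa},\infty)$, so Theorem~\ref{thm:1} transfers it to the gas.
\end{proof}

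\section{World lines -- Proof of Theorem~\ref{thm:2}}\label{sec:3}

We show that the limit of \eqref{fdd} does not depend on the model, and then identify it using the harmonic oscillator. Elements of $\fA$ supported in a half-line are dense in $\fA$. So Proposition~\ref{prop:trace} implies
\begin{equation}\label{omega}
\langle\Psi,A\Psi\rangle\to\omega_0(A)\qquad\text{for every }A\in\fA .
\end{equation}

\begin{prop}\label{prop:approx}
Let $A\in\fA$ and $\epsilon>0$. Let $G$ be either $e^{-s\cH}$ with $s>0$, or a fixed bounded function of the configuration in a fixed half-line $I=[-R,\infty)$. There is $A'\in\fA$, which does not depend on $\hbar$, $V$, $\mu$, $w$ or the statistics, such that
\[
\limsup_{\hbar\to0}\|GA\Psi-A'\Psi\|\le\epsilon .
\]
\end{prop}

\begin{proof}
Let $(\sigma_t)$ be the group of automorphisms of $\fA$ defined by $\sigma_t(a(\psi))=a(\psi_t)$. Suppose first that $A$ is a product of operators $a^\#(\psi)$ with $\psi\in\cS$. We move $e^{-it\cH}$ through the factors one at a time, using Proposition~\ref{prop:conj} and \eqref{bdd}. This gives
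\[
\|e^{-it\cH}A\Psi-\sigma_t(A)\Psi\|\to0\qquad\text{for each }t\in\R .
\]
By linearity and density, the same holds for all $A\in\fA$. Since $\cH\ge0$, we have $e^{-s\cH}=\int\frac{s}{\pi(s^2+t^2)}e^{-it\cH}\dd t$. By dominated convergence, the first case follows with $A'=\int\frac{s}{\pi(s^2+t^2)}\sigma_t(A)\dd t$.

In the second case, we approximate $A$ in norm and enlarge $I$, so that $GA$ is a bounded operator on $\cF_I$. The operators $a^\#(\psi)$, $\psi\in L^2(I)$, act irreducibly on $\cF_I$. By Kaplansky's density theorem, the algebra that they generate contains an element $A'$ with $\tr(\varrho_0^I|GA-A'|^2)\le\epsilon^2$. Now $\|(GA-A')\Psi\|^2=\tr(\varrho^I|GA-A'|^2)$, and $\varrho^I\to\varrho_0^I$ in trace norm by Proposition~\ref{prop:trace}.
\end{proof}

\paragraph{Finite-dimensional distributions.}
By Theorem~\ref{thm:1}, $N\to\infty$. In \eqref{fdd}, take for $B_i$ the indicator of an event $\{y_1\le s_{i1},\dots,y_k\le s_{ik}\}$, which depends only on the configuration in a half-line. All the factors in \eqref{fdd} are contractions. We apply Proposition~\ref{prop:approx} to them from right to left. For every $\epsilon>0$, this produces $A\in\fA$, independent of the model, such that \eqref{fdd} is within $\epsilon+o(1)$ of $\langle\Psi,A\Psi\rangle$. By \eqref{omega}, the quantity \eqref{fdd} converges, and its limit is the same for all the models satisfying (V) and (W).

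One of these models consists of fermions with $V(x)=x^2$ and $w=0$. Its world lines form the stationary Dyson Brownian motion of the GUE, with generator $\sum_j\partial_{y_j}^2$ plus a drift. Under our edge scaling, its finite-dimensional distributions converge to those of the Airy line ensemble \cite{TW04,CH}. This identifies the limit.

\paragraph{Tightness.}
We use Davies' method of exponential weights \cite{Da}. Let $F$ be a bounded Lipschitz function on $\Lambda_N$ with $|\nabla F|\le1$, and let $z\in\R$. For $\Phi$ in the form domain,
\[
\operatorname{Re}\fh(e^{-zF}\Phi,e^{zF}\Phi)=\fh(\Phi)-z^2\big\||\nabla F|\Phi\big\|^2\ge-z^2\|\Phi\|^2 .
\]
Hence $\|e^{-zF}e^{-t\cH}e^{zF}\|\le e^{z^2t}$ for $t\ge0$. We take for $F$ a truncation of the $j$-th coordinate. By \eqref{fdd} and Fatou's lemma,
\[
\mathbb E\,e^{z(y_j(t)-y_j(0))}\le e^{z^2t}\qquad\text{for all }z\in\R .
\]
It follows that $\mathbb E|y_j(t)-y_j(0)|^4\le Ct^2$, with an absolute constant. By stationarity and Kolmogorov's criterion, the world lines have a continuous version. As $y_j(0)$ converges in distribution, they are tight for locally uniform convergence. This completes the proof of Theorem~\ref{thm:2}. \qed

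\appendix
\section{The commutator identity}\label{app}

We prove Lemma~\ref{lem:id}. Let $\widetilde\Phi$ be the antisymmetric function which equals $\Phi$ on the chamber. In this notation, $a(x)\Phi$ corresponds to $\widetilde\Phi(x,\cdot)$, and $a^*(\psi)\Phi$ corresponds to
\begin{equation}\label{astar}
(x_0,\dots,x_n)\mapsto\sum_{k=0}^n(-1)^k\psi(x_k)\,\widetilde\Phi(x_0,\dots,x_{k-1},x_{k+1},\dots,x_n).
\end{equation}
The function $\widetilde\Phi$ is $H^1$ in each chamber, and its derivative in the first variable there is $a'(x)\Phi$. For bosons it jumps across the diagonals: $\widetilde\Phi(x,y,\cdot)$ has the trace $\pm P(x)\Phi$ as $x-y\to0^\pm$.

We have the following identities on $\cQ$, the last one in the sense of distributions:
\begin{align}
a'(x)a^*(\psi)&=\psi'(x)-a^*(\psi)a'(x),\label{A1}\\
a'(x)a(\psi)&=-a(\psi)a'(x)-2\overline{\psi(x)}P(x),\label{A2}\\
\frac{\mathrm d}{\mathrm dx}\langle a(x)\Phi,\Theta\rangle&=\langle a'(x)\Phi,\Theta\rangle+2\langle P(x)\Phi,a(x)\Theta\rangle .\label{A3}
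\end{align}
The first is the derivative of \eqref{astar} in $x_0$. For the second, we differentiate $\int\overline{\psi(y)}\widetilde\Phi(y,x,\cdot)\dd y$ in $x$, after splitting the integral at $y=x$. The two boundary terms add up to $-2\overline{\psi(x)}P(x)\Phi$. For the third, note that $x\mapsto\widetilde\Phi(x,x_1,\dots,x_n)$ jumps at $x_j$ by $2(-1)^{j-1}P(x_j)\Phi$, evaluated at the other variables. Pairing these jumps with $\Theta$ gives the last term of \eqref{A3}.

The anticommutation relations also give, for $x\ne y$,
\begin{equation}\label{A4}
\begin{aligned}
a(y)a(x)a^*(\psi)&=a^*(\psi)a(y)a(x)+\psi(x)a(y)-\psi(y)a(x),\\
a(y)a(x)a(\psi)&=a(\psi)a(y)a(x).
\end{aligned}
\end{equation}
For each fixed $r=y-x$, these are identities between $L^2$ traces. Letting $r\to0$ shows that $P(x)$ commutes with $a^\#(\psi)$.

By \eqref{A1}, \eqref{A2} and the trace theorem, $a^\#(\psi)$ preserves $H^1$ regularity in the chambers. It preserves the fermionic boundary condition because it commutes with $P(x)$. It preserves finiteness of the potential energy because $U$ grows at most polynomially. Hence it preserves $\cQ$.

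We now compute $\mathcal C_\psi(\Phi,\Theta)$ term by term. The constant $\lambda^2E$ does not contribute, and the potential contributes $\langle\Phi,a^*(U\psi)\Theta\rangle$. The kinetic form is $\int\langle a'(x)\Phi,a'(x)\Theta\rangle\dd x$. By \eqref{A1} and \eqref{A2}, it contributes
\[
\int\psi'(x)\langle a'(x)\Phi,\Theta\rangle\dd x+2\int\psi(x)\langle P(x)\Phi,a'(x)\Theta\rangle\dd x .
\]
Integrating by parts with \eqref{A3}, this equals $\langle\Phi,a^*(-\psi'')\Theta\rangle+\mathcal R_1$. The interaction form is
\[
\frac12\iint_{r\neq0}\langle a(x+r)a(x)\Phi,a(x+r)a(x)\Theta\rangle\dd x\dd w_\lambda(r)+\frac{w_\lambda(\{0\})}2\int\langle P(x)\Phi,P(x)\Theta\rangle\dd x .
\]
The second term does not contribute, since $P(x)$ commutes with $a^\#(\psi)$. By \eqref{A4}, the first contributes $\mathcal R_2$. \qed

\end{document}
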